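\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{q}[prop]{Question}
\def\p{\partial}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\cL{{\mathcal L}}
\def\cH{{\mathcal H}}
\def\cC{{\mathcal C}}
\def\fh{{\mathfrak h}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Ricci flow on complete shrinking K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Chen and Tian \cite{CT} showed that the K\"ahler-Ricci flow on a Fano K\"ahler-Einstein manifold converges exponentially to a K\"ahler-Einstein metric when the initial bisectional curvature is nonnegative and somewhere positive. Later work removed the curvature assumption and allowed the limit to be a compact soliton. In this paper we remove compactness.

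Write $dd^c=\sqrt{-1}\p\bar\p$. A \emph{shrinker} is a complete connected K\"ahler manifold $(X^n,\omega)$ with a real function $f$ such that $\Ric(\omega)+dd^cf=\omega$ and $Z=g^{i\bar j}f_{\bar j}\p_i$ is holomorphic. Let $\sigma_t$ be the flow of $V={\rm Re}\,Z$. The Killing field $JV$ generates a compact torus $\TT$, and \emph{invariant} will mean $\TT$-invariant. For $\omega_t=\omega+dd^cu_t$, the normalized flow $\p_t\omega_t=\omega_t-\Ric(\omega_t)$ reads
\begin{equation}\label{flow}
\frac{\p u}{\p t}=\log\frac{(\omega+dd^cu)^n}{\omega^n}+u+f .
\end{equation}
The operator $V-g^{i\bar j}\p_i\p_{\bar j}$ has discrete spectrum on $L^2(e^{-f}\omega^n)$. Let $\lambda$ be its least eigenvalue which exceeds $1$ and has an eigenfunction that is not pluriharmonic. We say that $\omega_t$ \emph{converges exponentially to the shrinker} if there is an automorphism $\gamma$ of $X$, commuting with $V$, such that
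\begin{equation}\label{conv}
\|\sigma_{-t}^*\omega_t-\gamma^*\omega\|_{C^k(K)}=O(e^{-\kappa t})\qquad(t\to\infty)
\end{equation}
for every compact $K\subset X$, every $k$ and every $\kappa<\lambda-1$.

\begin{theo}\label{main}
Let $(X,\omega,f)$ be a shrinker with bounded curvature, compact or not. Let $\mathcal P$ be the set of functions $u$ which are bounded, as is each of their covariant derivatives, and satisfy $\omega+dd^cu\ge c\,\omega$ for some $c>0$. For every invariant $u_0\in\mathcal P$, the K\"ahler-Ricci flow from $\omega+dd^cu_0$ exists for all time and converges exponentially to the shrinker. The same holds for every $u_0\in\mathcal P$ in a $C^0$ neighborhood of the set of invariant potentials.
\end{theo}

\begin{rem}
An invariant $u_0$ need not be small. If $X$ is K\"ahler-Einstein, then $V=0$ and every potential is invariant. So Theorem \ref{main} contains the convergence theorem of \cite{CT} for manifolds, and its extension to arbitrary initial metrics by Perelman and Tian-Zhu.
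\end{rem}

The result is in fact local. By Sun and Zhang \cite{SZ}, there is a proper equivariant holomorphic map $\pi$ from $X$ onto an affine cone in some $\CC^k$ (see Section 2.3). Put $\rho=|\pi|^2$.

\begin{theo}\label{local}
Let $(X,\omega,f)$ be a shrinker with bounded curvature and let $U=\{\rho<r\}$, $r>0$. Let $u_t$, $t\ge0$, be a smooth invariant solution of \eqref{flow} on a neighborhood of $\overline U$. Suppose that
\begin{equation}\label{hyp}
|u_t|\le Ce^t\ \text{ on }\overline U,\qquad Vu_t\ge C^{-1}e^t-C\ \text{ on }\p U .
\end{equation}
Then $\omega_t$ converges exponentially to the shrinker. Moreover, there is $\delta>0$ such that the same holds for every solution $u'_t$, invariant or not, with $|u_t'-u_t|\le\delta e^t$ on $\overline U$.
\end{theo}

For the unnormalized flow, \eqref{hyp} says that the potential stays bounded and that $U$ does not shrink to zero symplectic size. These conditions are easy to verify. Here is an example.

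\begin{cor}\label{blowup}
Let $(M',\eta)$ be a compact K\"ahler manifold of dimension $n\ge2$ with a holomorphic circle action. Let $p:M\to M'$ be the blow-up of a fixed point with weights $(1,\dots,1)$. Let $\hat\omega_0$ be a circle-invariant K\"ahler metric in $p^*[\eta]+2\pi c_1(M)$, and let $\p_s\hat\omega_s=-\Ric(\hat\omega_s)$ for $0\le s<1$. Then, near the exceptional divisor, $\omega_t=e^t\hat\omega_{1-e^{-t}}$ converges exponentially to the Feldman-Ilmanen-Knopf shrinker on the blow-up of $\CC^n$. The same holds for all K\"ahler metrics $\hat\omega_0+dd^cv$ with $\sup|v|$ small.
\end{cor}

\begin{rem}
One would like Theorem \ref{main} for every $u_0\in\mathcal P$. For compact $X$, convergence from all initial metrics is known \cite{DS,GPS}. For noncompact $X$ we do not prove it; see Section 8.
\end{rem}

We now describe earlier work. Perelman announced that the curvature assumption in \cite{CT} is unnecessary. Using his estimates (see \cite{ST}), Tian and Zhu \cite{TZ1,TZ2} proved this, and treated compact solitons with invariant initial data. Dervan and Sz\'ekelyhidi \cite{DS} removed the invariance. Guo, Phong and Sturm \cite{GPS} gave a short proof of convergence in the gauge $\sigma_t$. Weak convergence on singular Fano varieties is studied in \cite{BBEGZ}.

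Noncompact shrinkers include those of \cite{FIK,BCCD} and products of compact shrinkers with $\CC^k$. Guo and Song \cite{GS} showed that the shrinker of \cite{FIK} models the contraction of the exceptional divisor for $U(n)$-invariant flows on the blow-up of $\CC P^n$. For surfaces no symmetry is needed \cite{CHM}, and linear stability is proved in \cite{NO}. Singularities of compact flows without symmetry have recently been studied by Chen, Hallgren and Lavoyer \cite{CHL} and by Jian and Song \cite{JS}. In view of those papers, the point of Corollary \ref{blowup} is the convergence in fixed holomorphic coordinates, with a rate. We know of no earlier convergence theorem for large initial data on a general noncompact shrinker.

The proof uses neither Perelman's estimates nor a Moser-Trudinger inequality. We study the initial velocity $a$ of the Mabuchi geodesic from the shrinker to the evolving metric. It lies below the K\"ahler potential. It is a \emph{supersolution} of the linearized flow, whereas the potential is a subsolution. Its $L^2$ norm is almost decreasing, by convexity of the Ding functional. For invariant metrics, $a$ is determined separately on each level of the moment map, and this lets us localize the argument.

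Several ideas are borrowed. The supersolution property rests on Berman's observation \cite{Berman} that the flow preserves plurisubharmonic variation. The convexity is Berndtsson's \cite{Bo}; it was applied to noncompact shrinkers in \cite{Cif,Esp}. Differentiating geodesic distances along a flow goes back to Calabi and Chen \cite{CC}; see also \cite{His}. We describe $a$ by envelopes as in \cite{DR}, and we use Tian's $\alpha$-invariant argument \cite{Tian}. The last step is an iteration in the manner of Savin \cite{Savin}, which was applied to singular K\"ahler metrics in \cite{CS}.

Section 2 collects known results and the linear theory. Section 3 treats the velocity $a$. We prove the $C^0$ estimates in Section 4, choose the gauge in Section 5, and obtain exponential decay in Section 6. The main theorems are proved in Section 7, and Section 8 contains remarks and questions.

\section{Setup and known results}

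\subsection{Setup of notations}

Fix a shrinker with bounded curvature. Put $\Delta=g^{i\bar j}\p_i\p_{\bar j}$, $R=g^{i\bar j}R_{i\bar j}$ and $\cL=\Delta-V+1$. We normalize $f$ by the soliton identity $\cL f=0$; this changes solutions of \eqref{flow} only by $O(e^t)$ constants. Set $F=f+n$ and $W=e^{F/16}$. Then
\begin{equation}\label{id}
VF=|\p f|^2=F-R,\qquad \cL F=n .
\end{equation}
We have $R\ge0$ by \cite{BLC}, so $0\le VF\le F$. By \cite{CZ}, $1+F$ is comparable to $1+d(x_0,\cdot)^2$ and the volume growth is polynomial. Since $R$ is bounded, $e^{-s}F\circ\sigma_s$ converges uniformly as $s\to\infty$ to a continuous function $\hat F\ge 0$ with
\begin{equation}\label{Fhat}
F-C\le\hat F\le F,\qquad \hat F\circ\sigma_s=e^s\hat F .
\end{equation}

A \emph{weight} is a possibly singular metric $\phi$ on $-K_X$ over an open set, written additively. Thus $e^{-\phi}$ is a volume form and the difference of two weights is a function. We call $\phi$ \emph{positive} if it is smooth and $dd^c\phi>0$. In that case $\Delta_\phi$ is its Laplacian and
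\[
\MA(\phi)=(dd^c\phi)^n\Big/\int_Xe^{-f}\omega^n .
\]
Let $\mu$ be the probability measure proportional to $e^{-f}\omega^n$, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. Define $\phi_\omega$ by $e^{-\phi_\omega}=\mu$, so that $dd^c\phi_\omega=\omega$.

The \emph{moment map} of a positive invariant weight is
\[
y_\phi=\frac{d}{ds}\Big|_{s=0}\sigma_s^*\phi=f+V(\phi-\phi_\omega).
\]
Its $(1,0)$-gradient with respect to $dd^c\phi$ is $Z$. Hence $y_\phi$ increases along the orbits of $V$, and $\sigma_s^*\phi$ is convex in $s$.

Given $c_0>0$, we put $Y_t=c_0e^t$ and $\chi_t(y)=\chi(y-Y_t)$. Here $0\le\chi\le1$ is a fixed smooth function, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. We write $\err(t)$ for any quantity bounded in absolute value by $C\exp(-e^t/C)$.

\subsection{The modified K\"ahler-Ricci flow}

If $u$ solves \eqref{flow}, then $\tilde\phi=\phi_\omega+u$ solves
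\begin{equation}\label{wflow}
\p_t\tilde\phi=\log\big(\MA(\tilde\phi)/e^{-\tilde\phi}\big),
\end{equation}
and $\phi=\sigma_{-t}^*\tilde\phi=\phi_\omega+\varphi$ solves the \emph{modified flow}
\begin{equation}\label{mod}
\p_t\varphi=\log\frac{(\omega+dd^c\varphi)^n}{\omega^n}-V\varphi+\varphi .
\end{equation}
By concavity, $(\p_t-\cL)\varphi\le0$. One obtains new solutions by pulling back $\phi$ by an automorphism commuting with $V$, or by adding $e^th\circ\sigma_{-t}$ with $h$ pluriharmonic.

Equation \eqref{mod} is degenerate parabolic everywhere, and it is smooth and uniformly parabolic near the solution $0$. So the parabolic form of Savin's theorem, due to Y. Wang \cite{YW}, together with the Schauder estimates, gives the following.

\begin{theo}\label{savin}
Let $K$ be a compact subset of an open set $O$ in space-time. There are $\epsilon_K>0$ and constants $C_k$ such that every smooth solution of \eqref{mod} on $O$ with $\sup_O|\varphi|\le\epsilon_K$ satisfies $\|\varphi\|_{C^k(K)}\le C_k\sup_O|\varphi|$ for all $k$.
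\end{theo}

\subsection{Results on shrinkers}

Sun and Zhang \cite{SZ} proved that every shrinker is a polarized Fano fibration. This means that there is a $\TT$-equivariant projective morphism $\pi$, with connected fibers, from $X$ onto a normal affine variety, that $-K_X$ is $\pi$-ample, and that $V$ acts with positive weights on the nonconstant homogeneous functions of the base.

We may thus write $\pi=(z_1,\dots,z_k)$, where the $z_j$ are $\TT$-eigenfunctions and $V|z_j|^2=c_j|z_j|^2$ with $c_j>0$. We may also choose $\TT$-eigensections $s_0,\dots,s_l$ of some $-mK_X$ which, together with $\pi$, embed $X$ in $\CC^k\times\CC P^l$. When $X$ is compact, $k=0$ and $\rho=0$.

The set $X_0=\{\rho=0\}$ is compact and connected. Every backward orbit of $V$ approaches $X_0$, and every forward orbit outside $X_0$ leaves all compact sets. In particular $X_0=\{\hat F=0\}$. Fix a number
\[
y_*>\max\big(n+2,\ \max\nolimits_{X_0}f\big).
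\]
A \emph{standard domain} is the image $U$ of some $\{\rho<r\}$ under an automorphism commuting with $V$. Each orbit outside $X_0$ crosses $\p U$ exactly once, transversally and outward. If $\phi$ is positive and invariant near $\overline U$, then the minimum of $y_\phi$ on $\overline U$ is attained at a zero of $V$. Hence $y_\phi\ge-n$.

\subsection{The linearized flow}

Let $p(s)=(1+15e^s)^{-1}$, so that $p'=-p(1-p)$, and put
\[
B_s=\exp\Big(s+n\int_0^sp+p(s)F\Big),\qquad s\ge0 .
\]
From \eqref{id} we get $\cL B_s\le(1+np-p(1-p)F)B_s$. Thus
\begin{equation}\label{barrier}
(\p_s-\cL)B_s\ge0,\qquad B_0=W,\qquad e^{e^{-s}F/16}\le e^{-s}B_s\le Ce^{e^{-s}F/15},
\end{equation}
and also $B_s\le Ce^sW$.

The Bakry-\'Emery tensor of $(X,\omega,\mu)$ is a positive multiple of the metric. So $\cL$ has discrete spectrum \cite{ChZ}. Moreover, the semigroup $P_s$ of $\Delta-V$ satisfies F.-Y. Wang's inequality \cite{FYW}:
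\[
(P_sv)^2(x)\le P_s(v^2)(x')\exp\big(c(s)d(x,x')^2\big),\qquad\lim_{s\to\infty}c(s)=0 .
\]
Integrating in $x'$ over a fixed ball, we find $T_0>0$ such that
\begin{equation}\label{kernel}
|e^{T_0\cL}v|\le C\|v\|\,W .
\end{equation}

\begin{lem}\label{spec}
Let $\fh$ be the space of real invariant functions in the $L^2(\mu)$ kernel of $\cL$.
\begin{enumerate}
\item The eigenfunctions of $V-\Delta$ with eigenvalue less than $\lambda$ are spanned by $\fh$ and by pluriharmonic eigenfunctions. The invariant ones with eigenvalue less than $1$ are constant.
\item For $\theta\in\fh$ we have $|\theta|\le C\|\theta\|(1+F)$, and $V_\theta={\rm Re}\,\nabla^{1,0}\theta$ is real holomorphic. The fields $V_\theta$, $JV_\theta$ generate a Lie group $G$ of automorphisms commuting with $V$ and $\TT$.
\item Let $\gamma_\theta$ be the time one map of $V_\theta$. Then $\gamma_{s\theta}^*\phi_\omega$ is plurisubharmonic (psh) on $X\times\CC$, where $s$ is the real part of the second variable. Its $s$-derivative is $\theta\circ\gamma_{s\theta}$.
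\end{enumerate}
\end{lem}

\begin{proof}
The operators $\Box=\bar Z-\Delta$ and $\overline\Box=Z-\Delta$ have mean $V-\Delta$, and their difference is a multiple of $JV$. So each complexified eigenspace is spanned by joint eigenfunctions $v$ of $\Box$, $\overline\Box$ and $\TT$. The weighted Bochner formula
\[
\|\Box v\|^2=\|\bar\nabla\bar\nabla v\|^2+\|\bar\p v\|^2
\]
and its conjugate hold for such $v$, since compactly supported functions of the same $\TT$-weight are dense in the graph norm. Thus $v$ is holomorphic, or antiholomorphic, or both of its eigenvalues are at least $1$. In the last case, if their mean is $1$, then both equal $1$; so $v$ is invariant and $\bar\nabla\bar\nabla v=0$. For invariant $v$ the two eigenvalues agree. This proves (1) and the holomorphicity in (2).

For $\theta\in\fh$, \eqref{kernel} gives $|\theta|\le C\|\theta\|W$. The heat semigroup is minimal, so $|\theta|=|e^{s\cL}\theta|\le C\|\theta\|B_s$. Choosing $e^s=1+F$ gives the growth bound.

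The field $V_\theta$ is invariant and holomorphic, so it commutes with $V$. The field $JV_\theta$ is Killing and preserves $f$. It follows that $\fh$ is closed under the Poisson bracket, and that these fields span a finite-dimensional Lie algebra. The flow of any element exists for some uniform time on a standard domain $U$, and hence for the same time on each $\sigma_s(U)$. So all elements are complete, and Palais' theorem gives $G$.

Finally, the complex flow of $V_\theta$ pulls $\phi_\omega$ back to a psh weight on $X\times\CC$. Since $JV_\theta$ preserves $\mu$ and ${\rm div}_\mu V_\theta=-\theta$, we get (3).
\end{proof}

\begin{lem}\label{comp}
Fix $c_0,C_0,T>0$. Let $v$ be a Lipschitz function on $\{f\le Y_t-1\}\times[t,t+T]$ with $|v|\le C_0e^t$ and $(\p_t-\cL)v\ge0$ weakly. Then
\[
v(t+T)\ge e^{T\cL}\big(\chi_t(f)v(t)\big)-\err(t)W
\]
on $\{f\le Y_t-1\}$, and at any other point where $v(t+T)$ is defined and at least $-C_0e^t$.
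\end{lem}

\begin{proof}
The function $v(t+s)-e^{s\cL}(\chi_tv(t))$ is $O(e^t)$, and it vanishes on $\{f\le Y_t-2\}$ when $s=0$. For $0\le s\le T$, a suitable multiple $\err(t)B_s$ dominates it wherever $f\ge Y_t-2$. Apply the maximum principle on $\{f\le Y_t-2\}$.
\end{proof}

\section{Estimates of geodesic velocities}

Let $U$ be a standard domain. Let $\phi_0,\phi_1$ be positive invariant weights near $\overline U$, with moment maps $y_0,y_1$. Let $Y$ be a number with $y_0,y_1>Y$ on $\p U$. For $x\in U$ define
\[
a(\phi_0,\phi_1)(x)=\sup\Big\{\inf_U(\phi_1-w):\ w\text{ invariant psh on }U,\ w\le\phi_0,\ w(x)=\phi_0(x)\Big\}.
\]
We write $a=a(\phi_0,\phi_1)$ and $b=-a(\phi_1,\phi_0)$. These functions are invariant, and
\begin{equation}\label{ab}
\inf(\phi_1-\phi_0)\le a\le\phi_1-\phi_0\le b\le\sup(\phi_1-\phi_0).
\end{equation}

\begin{lem}\label{lip}
If $\phi_0$ is changed by $\epsilon$ in $C^2(\overline U)$ and $\phi_1$ by $\epsilon$ in $C^0(\overline U)$, then $a$ changes by $O(\epsilon)$.
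\end{lem}

\begin{proof}
This is clear for $\phi_1$. If $w$ is a competitor for $\phi_0$ and $\|v\|_{C^2}\le\epsilon$, then $(1-C\epsilon)w+C\epsilon\phi_0+v$ is a competitor for $\phi_0+v$. The same holds with $\phi_0$ and $\phi_0+v$ exchanged.
\end{proof}

Let $\cH_y$ be the set of invariant psh weights $w\not\equiv-\infty$ on $X$ with $\sigma_s^*w=w+sy$ for all $s$. For $w\in\cH_y$ with $y<Y$, put
\[
\ell_{\phi_i}(w)=\min_{\overline U}(\phi_i-w),\qquad\beta(w)=\ell_{\phi_1}(w)-\ell_{\phi_0}(w).
\]
Since $V(\phi_i-w)=y_i-y$, the minimum is attained only at points of $U$ where $y_i=y$. We say that $w$ \emph{touches} $\phi_i$ at these points.

\begin{lem}\label{hom}
If $y=y_0(x)<Y$, then $a(x)=\sup\{\beta(w): w\in\cH_y\text{ touches }\phi_0\text{ at }x\}$, and the set is not empty. In particular, $a$ is independent of $U$ on $\{y_0<Y\}$.
\end{lem}

\begin{proof}
If $w$ touches $\phi_0$ at $x$, then $w+\ell_{\phi_0}(w)$ is a competitor. Conversely, let $w$ be a competitor, for instance $\phi_0$. Put
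\[
\hat w(x')=\inf\{(\sigma_s^*w)(x')-sy:\ \sigma_sx'\in U\},\qquad x'\in X .
\]
Since $U$ is a sublevel set of an invariant psh function, $\hat w$ is psh by Kiselman's minimum principle \cite{Kis}. The convex function $s\mapsto(\sigma_s^*w)(x)$ lies below $(\sigma_s^*\phi_0)(x)$, with equality at $s=0$. So it has slope $y$ there, and $\hat w(x)=w(x)$. Thus $\hat w\in\cH_y$ touches $\phi_0$ at $x$, and $\hat w\le w$ on $U$.
\end{proof}

We next identify $a$ with the velocity of a geodesic on a compact manifold. After applying an automorphism, assume $U=\{\rho<r\}$. Let $\overline X$ be an equivariant resolution of the closure of $X$ in $\CC P^k\times\CC P^l$ which is an isomorphism over $X$. Let $s_\infty$ define an invariant exceptional divisor whose negative is relatively ample. For an invariant norm and small $\epsilon>0$, the curvature of
\[
\phi_*=\tfrac1m\log\textstyle\sum|s_j|^2+\log(1+\rho)+\epsilon\log|s_\infty|^2
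\]
extends to a K\"ahler form on $\overline X$.

Take $r<r'<r''$ close to $r$, and take $A$ large. Let $\bar\phi_i$ be the regularized maximum of $\phi_i$ and $\phi_*+A\log\frac{1+\rho}{1+r'}$ on $\{\rho\le r''\}$, and the second of these weights elsewhere. Then $\bar\phi_i=\phi_i$ near $\overline U$, the forms $dd^c\bar\phi_i$ are invariant K\"ahler forms on $\overline X$, and $\bar\phi_1-\bar\phi_0$ is smooth on $\overline X$. We call any pair with these three properties an \emph{extension}. By monotonicity along orbits, its moment maps exceed $Y$ outside $U$. The extension just built also satisfies $|\bar\phi_1-\bar\phi_0|\le1+\sup_U|\phi_1-\phi_0|$.

Fix an invariant volume form $\Omega$ on $\overline X$. By X.X. Chen's theorem \cite{Chen}, for each $\epsilon>0$ there is a unique smooth path $\Phi$ of K\"ahler potentials from $\bar\phi_0$ to $\bar\phi_1$ with
\begin{equation}\label{epsgeo}
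(\Phi_{ss}-|\p\Phi_s|^2)\MA(\Phi)=\epsilon\,\Omega,\qquad0\le s\le1 .
\end{equation}
It is invariant and depends smoothly on the endpoints. As $\epsilon\to0$ its complex Hessian in $(x,s)$ stays bounded. It converges in $C^1$ to the weak geodesic $\Phi^0$, which is the largest path that is psh in $(x,s)$ and lies below the endpoints. Let $\bar a$ and $\bar b$ be the velocities of $\Phi^0$ at $s=0$ and $s=1$. They are Lipschitz and bounded by $\sup|\bar\phi_1-\bar\phi_0|$.

\begin{lem}\label{vel}
For any extension, $\bar a=a$ on $\{y_0<Y\}$ and $\bar b=b$ on $\{y_1<Y\}$.
\end{lem}

\begin{proof}
Let $y=y_0(x)<Y$. The weight $\inf_{0\le s\le1}(\Phi^0-s\bar a(x))$ is psh. It is a competitor at $x$, because $\Phi^0$ is convex in $s$. Hence $a(x)\ge\bar a(x)$.

Conversely, let $w\in\cH_y$ touch $\phi_0$ at $x$, with $\ell_{\phi_0}(w)=0$. Outside $U$, the functions $\bar\phi_i-w$ increase along orbits. So $w\le\bar\phi_0$ and $w+\beta(w)\le\bar\phi_1$ on $X$, and $w-\bar\phi_0$ extends to a $dd^c\bar\phi_0$-psh function on $\overline X$. Therefore $w+s\beta(w)\le\Phi^0$, which gives $\beta(w)\le\bar a(x)$. The claim for $b$ is symmetric.
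\end{proof}

Put $L(\phi)=-\log\int_Ue^{-\phi}$, and let $\mu_\phi=e^{L(\phi)-\phi}$. This is a probability measure on $U$.

\begin{prop}\label{geo}
Let $\Psi(\xi,y)$ be a smooth function which vanishes for $y\ge Y$.
\begin{enumerate}
\item $\int\Psi(a,y_0)\MA(\phi_0)=\int\Psi(b,y_1)\MA(\phi_1)$.
\item If $\phi_1$ depends smoothly on $t$, then
\[
\frac d{dt}\int\Psi(a,y_0)\MA(\phi_0)=\int\Psi_\xi(b,y_1)\,\dot\phi_1\,\MA(\phi_1).
\]
\item $\int\bar a\,d\mu_{\phi_0}\le L(\phi_1)-L(\phi_0)\le\int\bar b\,d\mu_{\phi_1}$.
\item If $\phi_0(t)$ and $\phi_1(t)$ solve the modified flow, then in the weak sense
\begin{align*}
(\p_t-\Delta_{\phi_0}+V-1)\,a&\ge0\quad\text{on }\{y_0<Y\},\\
(\p_t-\Delta_{\phi_1}+V-1)\,b&\le0\quad\text{on }\{y_1<Y\}.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
Along \eqref{epsgeo}, consider the Mabuchi connection $\nabla_sv=v_s-{\rm Re}\langle\p v,\p\Phi_s\rangle$. It is a torsion-free derivation and satisfies $\p_s\int v\MA(\Phi)=\int\nabla_sv\,\MA(\Phi)$. Also $\nabla_sy_\Phi=V\Phi_s-V\Phi_s=0$. Hence
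\[
\p_s\int_{\overline X}\Psi(\Phi_s,y_\Phi)\MA(\Phi)=\epsilon\int_{\overline X}\Psi_\xi\,\Omega ,
\]
which gives (1) in the limit. In the same way, $\nabla_t\Phi_s=\nabla_s\Phi_t$ and $\nabla_ty_\Phi=0$ give
\[
\p_t\int_0^1\!\!\int_{\overline X}\Psi\MA(\Phi)\,ds=\Big[\int_{\overline X}\Psi_\xi\Phi_t\MA(\Phi)\Big]_{s=0}^{s=1}-\epsilon\int_0^1\!\!\int_{\overline X}\Psi_{\xi\xi}\Phi_t\,\Omega\,ds .
\]
The function $\Phi_t$ solves the linearization of \eqref{epsgeo}, so it is bounded by its boundary values. Integrating in $t$ and letting $\epsilon\to0$ proves (2).

For (3), note that $U$ is weakly pseudoconvex and K\"ahler. An invariant holomorphic function on $U$ is constant on $X_0$ and along the orbits of $V$, hence constant. So the $L^2$ estimate for $\bar\p$ on $(-K_X)$-valued $(n,1)$-forms \cite{Dem} shows that the variance of an invariant function $v$ with respect to $\mu_\Phi$ is at most $\int|\p v|^2d\mu_\Phi$. Therefore
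\[
\p_s^2L(\Phi)=\int\Phi_{ss}\,d\mu_\Phi-{\rm Var}_{\mu_\Phi}(\Phi_s)\ge\int(\Phi_{ss}-|\p\Phi_s|^2)\,d\mu_\Phi\ge0 .
\]
Letting $\epsilon\to0$ gives (3).

For (4), it suffices to treat $a$. Pulling back by $\sigma_t$, we may assume that both weights solve \eqref{wflow}, and drop the term $V$. Fix a time $t_0$ and an extension at that time. Run the normalized K\"ahler-Ricci flow on $\overline X$ from each metric of the path \eqref{epsgeo}. These flows exist on a time interval that depends only on the K\"ahler class \cite{TZh}. Let $\Phi(t)$ be the corresponding solutions of \eqref{wflow} on $X$; their differences are smooth on $\overline X$. For $\mathcal D=\p_t-\Delta_\Phi-1$, differentiation in $s$ and the Bochner formula give
\[
\mathcal D\Phi_s=0,\qquad\mathcal D\Phi_{ss}=-|\p\bar\p\Phi_s|^2,\qquad\mathcal D|\p\Phi_s|^2=-|\p\bar\p\Phi_s|^2-|\nabla\nabla\Phi_s|^2 .
\]
So the inequality $\Phi_{ss}\ge|\p\Phi_s|^2$ persists, and $\Phi(t)$ lies below the weak geodesic between its endpoints $\phi_0'(t)$, $\phi_1'(t)$. These endpoints do not depend on $\epsilon$. Comparing velocities at $s=0$ and letting $\epsilon\to0$, we obtain
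\[
\bar a(\phi_0'(t),\phi_1'(t))\ge v(t),\qquad\text{where}\quad(\p_t-\Delta_{\phi'_0(t)}-1)v=0,\quad v(t_0)=\bar a(t_0).
\]

Near $\overline U$, the weights $\phi_i'(t)$ and $\phi_i(t)$ solve the same equation and agree at $t_0$. So they differ by $O((t-t_0)^2)$ in $C^2$. By Lemmas \ref{lip} and \ref{vel}, $a(t)\ge v(t)-O((t-t_0)^2)$ on compact subsets of $\{y_0<Y\}$, with equality at $t_0$. Pair this with a nonnegative test form and take the right derivative at $t_0$. Since $a$ is Lipschitz in $t$ and $t_0$ is arbitrary, this is the weak inequality.
\end{proof}

\begin{cor}\label{level}
\begin{enumerate}
\item For a continuous function $q$, the following are equivalent: $a\le q(y_0)$ on $\{y_0<Y\}$; $b\le q(y_1)$ on $\{y_1<Y\}$; $\beta\le q(y)$ on $\cH_y$ for all $y<Y$. The same holds for lower bounds.
\item $\int_Uq(y_1)\MA(\phi_1)\le\int_Xq(f)\MA(\phi_\omega)$ for continuous $q\ge0$.
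\item Let $\theta\in\fh$. If $|a(\phi_\omega,\phi_1)|\le q(f)$ on $\{f<Y\}$, then $|a(\phi_\omega,\gamma_\theta^*\phi_1)-\theta|\le q(f)$ on $\{f<Y\}$, provided that $f>Y$ on $\p U$ and on $\gamma_\theta^{-1}(\p U)$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The first two conditions are equivalent by Proposition \ref{geo}(1) and continuity. The first and third are equivalent by Lemma \ref{hom}, since every $w$ touches $\phi_0$ somewhere. For lower bounds, exchange $\phi_0$ and $\phi_1$.

(2) We may assume that $q$ has compact support. Apply Proposition \ref{geo}(1) to $\phi_\omega$ and $\bar\phi_1$ on a large standard domain, taking $A$ large in the construction of $\bar\phi_1$.

(3) Consider first the pair $(\phi_\omega,\gamma_\theta^*\phi_\omega)$. By Lemma \ref{spec}(3), $\inf_{0\le s\le1}(\gamma_{s\theta}^*\phi_\omega-s\theta(x))$ is a competitor at $x$. So $a\ge\theta$, and likewise $b\le\theta\circ\gamma_\theta$. Proposition \ref{geo}(1) then forces $a=\theta$. Next, (1) gives $|\ell_{\gamma_\theta^*\phi_1}-\ell_{\gamma_\theta^*\phi_\omega}|\le q(y)$ on $\cH_y$, because $\gamma_\theta$ preserves $\cH_y$. Conclude by Lemma \ref{hom}.
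\end{proof}

\section{$C^0$ estimates}

Let $u_t$ be as in Theorem \ref{local}. Then $\phi_t=\sigma_{-t}^*(\phi_\omega+u_t)$ is defined near the closure of $U_t=\sigma_t(U)$. By \eqref{hyp} and \eqref{Fhat}, there are constants $c_0,C_0,t_1$ such that, for $t\ge t_1$,
\begin{equation}\label{H}
|\phi_t-\phi_\omega|\le C_0e^t\ \text{ on }\overline U_t,\qquad f,\,y_{\phi_t}>Y_t\ \text{ on }\p U_t,\qquad Y_t>y_*+3 .
\end{equation}
In this section all constants depend only on the shrinker and on $c_0,C_0,t_1$.

We write $y=y_{\phi_t}$ and $\varphi=\phi_t-\phi_\omega$. The functions $a,b,\bar b,\beta$ refer to the pair $(\phi_\omega,\phi_t)$ on $U_t$. On $U_t$, put
\[
L(t)=L(\phi_t),\qquad\mu_t=\mu_{\phi_t},\qquad\nu_t=e^{-y}\MA(\phi_t).
\]
Subtracting $\int_{t_1}^tL=O(e^t)$ from $\phi_t$, we arrange that
\begin{equation}\label{norm}
\dot\phi=\log(\nu_t/\mu_t).
\end{equation}
This is the modified flow with $-L(t)$ added to its right side. We are still free to add a constant to $\phi_t$. Define
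\[
E=\int\chi_t(f)\,a\,d\mu,\qquad D=L-E,\qquad Q=\frac12\int\chi_t(f)\,a^2d\mu .
\]
Let $\underline\phi$ be the weight which equals $\phi_\omega$ on $\{f\le y_*\}$ and satisfies $\sigma_s^*\underline\phi=\underline\phi+sy_*$ on $\{f\ge y_*\}$ for $s\ge0$. Note that $\int_Xe^{-\underline\phi}<\infty$.

\begin{theo}\label{C0}
After adding a constant to $\phi_t$, we have $|L|+|E|\le Ct^{-1/2}$ and
\[
|a|\le CW\ \text{ on }\{f<Y_t\},\qquad\underline\phi-C\le\phi_t\le\phi_\omega+C(1+F)\ \text{ on }U_t .
\]
\end{theo}

We need two lemmas. By Corollary \ref{level}(2), $\nu_t(U_t)\le1$ and $\int e^{y/2}d\nu_t\le C$. In particular $H=\int\log(\mu_t/\nu_t)\,d\mu_t\ge0$. With $\chi=\chi_t(y)$, introduce the positive measure
\[
m_t=\chi\,(\dot\phi-1+e^{-\dot\phi})\,\nu_t+(1-\chi)\mu_t ,
\]
and denote its mass by $|m_t|$. By \eqref{norm},
\begin{equation}\label{m}
\chi\,\dot\phi\,\nu_t=m_t+\chi\nu_t-\mu_t .
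\end{equation}

\begin{lem}\label{energy}
We have $D\ge-\err(t)$, and
\[
\dot L\le-H,\qquad\dot E=|m_t|+\err(t),\qquad\dot Q\le-D+\int\bar b\,dm_t+\err(t).
\]
\end{lem}

\begin{proof}
The functions $a$ and $\bar a$ are $O(e^t)$, and $\mu(\{f\ge Y_t-2\})=\err(t)$. So the terms containing $\p_t\chi_t$ are $\err(t)$, and $L(\phi_\omega)=\err(t)$. The first inequality of Proposition \ref{geo}(3) now gives $D\ge-\err(t)$.

Differentiating on the fixed domain $U$ gives $\dot L=\int(\dot\phi+y)\,d\mu_t$. Here $\int y\,d\mu_t\le0$ by the divergence theorem, since $y=-{\rm div}_{\mu_t}V$ and $V$ points outward. Hence $\dot L\le-H$.

By Proposition \ref{geo}(2), $\dot E=\int\chi\dot\phi\,d\nu_t+\err(t)$ and $\dot Q=\int\bar b\chi\dot\phi\,d\nu_t+\err(t)$. Insert \eqref{m}. By Proposition \ref{geo}(1), $\int\chi\,d\nu_t=1+\err(t)$ and $\int\bar b\chi\,d\nu_t=E$. By Proposition \ref{geo}(3), $\int\bar b\,d\mu_t\ge L-\err(t)$.
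\end{proof}

It follows that $D$ is nonincreasing up to $\err(t)$, and that $L$ and $E$ are bounded and convergent. Moreover
\begin{equation}\label{diss}
\int_t^\infty(H+|m_\tau|)\,d\tau\le D(t)+\err(t).
\end{equation}
We choose the free constant so that $L\to0$. Then $0\le L\le D+\err(t)$. Put
\[
N(t)=\Big(1+\sup_{t_1\le\tau\le t}Q(\tau)\Big)^{1/2}.
\]

\begin{lem}\label{pointwise}
We have $a\ge-CNW$ on $\{f<Y_t\}$. On $U_t$ we have $\phi_t\ge\underline\phi-CN$ and $\bar b\le CN(1+n+y)$.
\end{lem}

\begin{proof}
In the normalization \eqref{norm}, Proposition \ref{geo}(4) gives $(\p_t-\cL)a\ge-L$. So $a-L(t)$ is a supersolution after time $t$. For fixed $T$, Lemma \ref{comp} yields
\begin{equation}\label{lower}
a(t+T)\ge e^{T\cL}\big(\chi_t(f)a(t)\big)-e^TL(t)-\err(t)W .
\end{equation}
Taking $T=T_0$ and using \eqref{kernel} proves the first claim. (On $[t_1,t_1+T_0]$ it follows from \eqref{ab}.)

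On $\{f\le y_*\}$ the second claim follows from $\varphi\ge a$. Outside this set, $\underline\phi$ equals $w_*=\inf_s(\sigma_s^*\phi_\omega-sy_*)\in\cH_{y_*}$. We have $\ell_{\phi_\omega}(w_*)=0$, and $\beta(w_*)\ge-CN$ by Corollary \ref{level}(1). So the second claim holds there too.

Now let $w\in\cH_{y'}$ with $y'\le y_*$ and $\ell_{\phi_\omega}(w)=0$. The function $w-\phi_\omega$ is $\omega$-psh and nonpositive on $X$. It vanishes at a point of the compact set $\{f\le y_*\}$, and $y'\ge-n$. The family of all such functions is relatively compact in $L^1_{\rm loc}$. By H\"ormander's integrability estimate, as in \cite{Tian}, there is $\alpha\in(0,\frac12]$ such that $e^{-\alpha(w-\phi_\omega)}$ has uniformly bounded integral over $\sigma_1(\{f\le y_*\})$.

Outside $\{f\le y_*\}$, the weight $(1-\alpha)\underline\phi+\alpha w$ has slope $(1-\alpha)y_*+\alpha y'\ge1$ along the orbits. Summing a geometric series gives $\int_Xe^{-(1-\alpha)\underline\phi-\alpha w}\le C$. Since $\phi_t\ge w+\beta(w)$ and $\phi_t\ge\underline\phi-CN$, we find
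\[
e^{-L}=\int_{U_t}e^{-\phi_t}\le Ce^{CN-\alpha\beta(w)} .
\]
Thus $\beta(w)\le CN$. Lemma \ref{hom}, with the weights exchanged, gives $b\le CN$ on $\{y\le y_*\}$.

Finally consider the operator $\p_t-\Delta_{\phi_t}+V-1$. The function $b$ is a subsolution, because $L\ge0$. The function $y$ is a solution, as one sees by differentiating the flow along its symmetry $\sigma_s$. Consider the compact region
\[
t_1\le\tau\le t,\qquad y_*\le y\le Y_\tau-1 .
\]
We have $b\le CN(t)\,y$ on its parabolic boundary, by the previous step and the bound $b\le Ce^\tau$. The maximum principle gives the same inequality inside. Where $y\ge Y_t-1$, we simply use $\bar b\le Ce^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C0}]
We first show that $N$ is bounded. For large $j$, put $I_j=[2^j,2^{j+1}]$ and
\[
N_j=N(2^j),\qquad D_j=|D(2^j)|+4^{-j},\qquad M_j=4^{-j}+\int_{I_j}\!\int(1+n+y)\,dm_t\,dt .
\]
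Choose a smooth function $g$ with $(y-8j)^+\le g(y)\le(y-8j+1)^+$. Proposition \ref{geo}(2) and \eqref{m} give
\[
\int g(y)\,dm_t\le\frac d{dt}\int\chi_t(f)g(f)\,a\,d\mu+\int g(y)\,d\mu_t+\err(t).
\]
The differentiated integral is at most $CN\|g(f)\|\le CNe^{-2j}$ in absolute value. By Jensen's inequality,
\[
\frac12\int g(y)\,d\mu_t\le H+\log\int e^{g(y)/2}d\nu_t\le H+Ce^{-4j}.
\]
Since $y\le8j+g(y)$, integration over $I_j$ and \eqref{diss} yield
\begin{equation}\label{r1}
M_j\le CjD_j+C4^{-j}N_{j+1}.
\end{equation}
On the other hand, Lemmas \ref{energy} and \ref{pointwise} give $N_{j+1}^2\le N_j^2+CN_{j+1}M_j$, and also a bound for $\int D$. Hence
\begin{equation}\label{r2}
N_{j+1}\le N_j+CM_j,\qquad\int_{I_j}D\,dt\le N_j^2+CN_{j+1}M_j .
\end{equation}

As $D_j\le C$, \eqref{r1} and the first inequality of \eqref{r2} imply $N_j\le Cj^2$ and $M_j\le Cj$. Since $D$ is almost nonincreasing, the second inequality then implies $D_j\le Cj^42^{-j}$. Thus $\sum jD_j<\infty$. Using \eqref{r1} and \eqref{r2} again, we get $N\le C$.

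With Lemma \ref{pointwise} and Corollary \ref{level}(1), this proves everything except the upper bound for $\varphi$. It also gives a constant $A$ such that $\beta\le A(1+n+y')$ on $\cH_{y'}$ for $y'<Y_t$.

Suppose that $y(x)=y'<Y_t$. Take $w\in\cH_{y'}$ with $w\le\phi_t$ and equality at $x$. Then $w\le\phi_\omega+\beta(w)$ on $X$. Pulling back by $\sigma_A$ gives $w\le\sigma_A^*\phi_\omega+A(1+n)$. Therefore $\varphi(x)\le e^AF(x)+A(1+n)$.

Suppose instead that $y(x)\ge Y_t$. Let $s_0\ge0$ satisfy $e^{s_0}F(x)\le Y_t/2$. For $0\le s\le s_0$ the point $\sigma_sx$ lies in $U_t$, and $V\varphi=y-f\ge Y_t/2$ there. Since $|\varphi|\le Ce^t$, this forces $s_0\le C$. Hence $F(x)\ge e^t/C$, and $\varphi(x)\le CF(x)$.
\end{proof}

\section{Choice of gauge}

Let
\[
\cC=\{(x,s):\ s\ge0,\ \hat F(x)\le e^s\}.
\]
In the unnormalized picture this is a fixed domain, followed up to the singular time. Call a smooth solution $\psi$ of the modified flow on $\cC$ \emph{$\epsilon$-close} if $|\psi-\phi_\omega|\le\epsilon e^s$.

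\begin{theo}\label{gauge}
Let $u_t$ be as in Theorem \ref{local}. For every $\epsilon>0$ there are $t_0>0$, $\gamma\in G$ and a constant $c$ such that
\[
\psi(s)=\gamma^*\sigma_{-t_0-s}^*(\phi_\omega+u_{t_0+s})+ce^s
\]
is defined on $\cC$ and is $\epsilon$-close.
\end{theo}

\begin{proof}
Normalize $\phi_t$ as in Theorem \ref{C0}. For $\gamma$ in a compact subset of $G$, the flows $\gamma^*\phi_t$ on $\gamma^{-1}(U_t)$ satisfy \eqref{H} with common constants. They have the same function $L(t)$ as $\phi_t$. So Theorem \ref{C0} applies to them uniformly.

Given $\Lambda>0$, use the levels $Y_t$ belonging to the set $\{\gamma_\theta:\|\theta\|\le\Lambda\}$. Let $\Xi(\theta)$ be the orthogonal projection to $\fh$ of $\chi_t(f)\,a(\phi_\omega,\gamma_\theta^*\phi_t)$. The map $\Xi$ is continuous by Lemmas \ref{lip} and \ref{hom}. Theorem \ref{C0} for $\phi_t$ and Corollary \ref{level}(3) give
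\[
\|\Xi(\theta)-\theta\|\le C'+\err(t),
\]
where $C'$ does not depend on $\Lambda$. Take $\Lambda=C'+1$. For large $t$, Brouwer's theorem applied to $\theta\mapsto\theta-\Xi(\theta)$ provides $\theta_t$ with $\|\theta_t\|\le\Lambda$ and $\Xi(\theta_t)=0$.

Apply \eqref{lower} to the flow $\gamma_{\theta_t}^*\phi$. At time $t$ the function $\chi_ta$ is invariant, bounded in $L^2(\mu)$ and orthogonal to $\fh$. Its mean tends to $0$. By Lemma \ref{spec}(1), discreteness of the spectrum and \eqref{kernel}, there is $c'>0$ such that, for each fixed $T\ge T_0$,
\[
a(\phi_\omega,\gamma_{\theta_t}^*\phi_{t+T})\ge-\big(Ce^{-c'T}+o(1)\big)W\qquad(t\to\infty).
\]
Hence there are $\tau_j\to\infty$, $\eta_j\to0$ and a bounded sequence $\gamma_j\in G$ such that
\[
\varphi_j:=\gamma_j^*\phi_{\tau_j}-\phi_\omega\ge a(\phi_\omega,\gamma_j^*\phi_{\tau_j})\ge-\eta_jW\quad\text{on }\{f<Y_{\tau_j}\}.
\]

Extend $e^{-\varphi_j}$ by zero. These functions are dominated by $Ce^{\phi_\omega-\underline\phi}\in L^1(\mu)$. Their upper limit is at most $1$, and their integrals $e^{-L(\tau_j)}$ tend to $1$. So $\varphi_j\to0$ in measure. The $\varphi_j$ are $\omega$-psh and locally uniformly bounded, so Hartogs' lemma gives $\limsup_j\sup_K\varphi_j\le0$ for compact $K$. Also $\varphi_j\le C(1+F)$. Therefore, for any fixed $\eta>0$, we have $\varphi_j\le\eta W$ once $j$ is large.

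Take $t_0=\tau_j$ and $\gamma=\gamma_j$, and choose $c$ so that $\psi(0)=\gamma_j^*\phi_{\tau_j}$. Then $|\psi(s)-\phi_\omega|\le Ce^{t_0+s}$. We claim that
\[
-\eta B_s\le a(\phi_\omega,\psi(s))\le\psi(s)-\phi_\omega\le\eta B_s\quad\text{on }\{f\le Y_{t_0+s}-1\}
\]
for all $s\ge0$, if $j$ is large. This holds at $s=0$. It holds on the lateral boundary, because there $B_s\ge e^s\exp(e^{t_0}/C)$ by \eqref{barrier}. Since $a$ is a supersolution and $\psi-\phi_\omega$ is a subsolution of $\p_s-\cL$, the claim follows from the maximum principle. For large $j$ this region contains $\cC$, and $B_s\le Ce^s$ on $\cC$. Take $\eta=\epsilon/C$.
\end{proof}

\section{Higher order estimates and exponential decay}

No symmetry is assumed in this section.

\begin{theo}\label{reg}
There is $\epsilon_0>0$ with the following property. If $\psi$ is $\epsilon_0$-close, then there is $\gamma\in G$ such that $\|dd^c\psi(s)-\gamma^*\omega\|_{C^k(K)}=O(e^{-\kappa s})$ for all compact $K$, all $k$ and all $\kappa<\lambda-1$.
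\end{theo}

We begin with the linear statement. Let $\mathfrak p$ be the span of the pluriharmonic eigenfunctions of $V-\Delta$ with eigenvalue less than $\lambda$. For $h\in\mathfrak p$ we have $e^{s\cL}h=e^sh\circ\sigma_{-s}$.

\begin{lem}\label{lin}
There are $C_1$ and a sequence $s_i\to\infty$ with the following property. If $\p_sv=\cL v$ and $|v|\le e^s$ on $\{s>0,\ \hat F<e^s\}$, then there are $\theta\in\fh$ and $h\in\mathfrak p$ with $\|\theta\|+\|h\|\le C_1$ and
\[
|v(s_i)-\theta-e^{s_i\cL}h|\le C_1e^{-(\lambda-1)s_i}W\qquad(i\ge1).
\]
\end{lem}

\begin{proof}
Take $c_0=\frac12$, and $s_i=s_0+iT_0$ with $s_0$ large. Put $v_i=\chi_{s_i}(f)v(s_i)$. Lemma \ref{comp}, applied to $\pm v$, gives
\begin{equation}\label{step}
|v(s_{i+1})-e^{T_0\cL}v_i|\le\err(s_i)W .
\end{equation}
Hence $\|v_{i+1}-e^{T_0\cL}v_i\|\le\err(s_i)$. These errors decay faster than any exponential.

Let $\Pi$ be the orthogonal projection to $\fh+\mathfrak p$. Then $e^{-s_i\cL}\Pi v_i$ converges, faster than any exponential, to some $\theta+h$ of bounded norm. On the orthogonal complement, $\cL\le-(\lambda-1)$ by Lemma \ref{spec}(1). Therefore
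\[
\|v_i-\theta-e^{s_i\cL}h\|\le Ce^{-(\lambda-1)s_i}.
\]
Now apply \eqref{kernel} and \eqref{step} once more.
\end{proof}

\begin{lem}\label{improve}
Let $0<\kappa<\lambda-1$. There are $T,\epsilon_1>0$ with the following property. If $\psi$ is $\epsilon$-close with $\epsilon\le\epsilon_1$, then there are $\theta\in\fh$ and $h\in\mathfrak p$ with $\|\theta\|+\|h\|\le C_1$ such that
\[
\psi'(s)=\gamma_{-\epsilon\theta}^*\big(\psi(T+s)-\epsilon\,e^{(T+s)\cL}h\big)
\]
is $e^{-\kappa T}\epsilon$-close.
\end{lem}

\begin{proof}
The time $T$ will be one of the $s_i$, chosen below in terms of $\kappa$ and the shrinker. Suppose that the conclusion fails for a sequence of $\epsilon$-close solutions with $\epsilon\to0$. By Theorem \ref{savin}, a subsequence of $(\psi-\phi_\omega)/\epsilon$ converges locally smoothly to a function $v$ as in Lemma \ref{lin}. Take $\theta$ and $h$ from that lemma, and put $\varphi'=\psi'-\phi_\omega$.

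By homogeneity and continuity of $\hat F$, we have $\hat F\circ\gamma\le\frac32\hat F$ for $\gamma\in G$ near the identity. So for small $\epsilon$, $\varphi'$ solves \eqref{mod} on
\[
\cC'=\{s\ge0,\ \hat F\le\tfrac12e^{T+s}\}.
\]
Lemma \ref{spec}(2) and (3) give $|\varphi'|\le C_2\,\epsilon\,e^{T+s}$ on $\cC'$, with $C_2$ independent of $T$. At $s=0$, $\varphi'/\epsilon$ converges uniformly to $v(T)-\theta-e^{T\cL}h$. Put $\eta=2C_1e^{-(\lambda-1)T}$. Then $|\varphi'(0)|\le\epsilon\eta W$ for small $\epsilon$.

On the lateral boundary of $\cC'$ we have $B_s\ge e^s\exp(e^T/32)$. On $\cC$ we have $B_s\le C_3e^s$. Fix $T\ge1$ so large that
\[
\eta\exp(e^T/32)\ge C_2e^T,\qquad C_3\eta\le\tfrac12e^{-\kappa T}.
\]
Then $|\varphi'|\le\epsilon\eta B_s$ on the parabolic boundary of $\cC'$.

The form $dd^cF=\omega-\Ric(\omega)$ is bounded, and $|\p F|^2\le F$. Hence on $\cC'$
\[
|dd^cB_s|\le C(p+p^2F)B_s\le C_T ,
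\]
uniformly in $s$. It follows that $\pm\big(\epsilon\eta B_s+\epsilon^{3/2}(e^s-1)\big)$ are a supersolution and a subsolution of \eqref{mod} on $\cC'$ when $\epsilon$ is small. Indeed the nonlinear terms are $O(\epsilon^2)$, whereas $(\p_s-\cL)(e^s-1)=1$. By comparison,
\[
|\varphi'|\le\big(\tfrac12e^{-\kappa T}\epsilon+\epsilon^{3/2}\big)e^s\quad\text{on }\cC .
\]
For small $\epsilon$ this is the desired conclusion, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Fix one $\kappa\in(0,\lambda-1)$, put $\epsilon_0=\epsilon_1$, and iterate Lemma \ref{improve}. We obtain $\Gamma_i\in G$ such that $\Gamma_i^*\psi(iT+\cdot)$ differs by a pluriharmonic function from an $e^{-i\kappa T}\epsilon_0$-close solution. Moreover $\Gamma_i^{-1}\Gamma_{i+1}$ is within $Ce^{-i\kappa T}$ of the identity. So $\Gamma_i$ converges at this rate to some $\Gamma\in G$.

Given $K$, choose $s_K$ so that $\{s>0,\ \hat F<e^s\}$ contains $K\times[s_K,s_K+T]$. For large $i$, Theorem \ref{savin} gives
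\[
\|\Gamma_i^*dd^c\psi(iT+s)-\omega\|_{C^k(K)}\le Ce^{-i\kappa T},\qquad s_K\le s\le s_K+T .
\]
This proves the estimate for this $\kappa$, with $\gamma=\Gamma^{-1}$. The iterates become $\epsilon$-close for every $\epsilon$. We may therefore restart the argument with any other $\kappa<\lambda-1$, and the limit metric is the same.
\end{proof}

\section{The proof of main theorems}

\begin{proof}[Proof of Theorem \ref{local}]
Apply Theorem \ref{gauge} with $\epsilon=\epsilon_0/2$, and put $\delta=e^{-t_0}\epsilon_0/2$. If $|u'_t-u_t|\le\delta e^t$, then the same $t_0,\gamma,c$ turn $u'$ into an $\epsilon_0$-close solution. Theorem \ref{reg} gives \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the criterion of Lott and Zhang \cite{LZ}. Let $\omega_0$ be complete, with bounded curvature and bounded derivatives of curvature. Suppose that $\omega_0-s\Ric(\omega_0)+dd^cv$ is uniformly equivalent to $\omega_0$ for some $v$ which is bounded with all derivatives. Then the unnormalized flow exists on $[0,s)$. On compact subintervals it is uniformly equivalent to $\omega_0$, and its potential is bounded with all derivatives.

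Let $\omega_0=\omega+dd^cu_0$ with $u_0\in\mathcal P$. Let $\omega^{(s)}$, $s<1$, be the self-similar unnormalized flow with $\omega^{(0)}=\omega$. Then $\omega_0-s\Ric(\omega_0)+dd^cv=\omega^{(s)}$ for
\[
v=-u_0-s\log\frac{\omega_0^n}{\omega^n}+\int_0^s\log\frac{(\omega^{(\tau)})^n}{\omega^n}\,d\tau .
\]
By Shi's estimates, the criterion applies for every $s<1$. So \eqref{flow} has a solution for all $t\ge0$.

The difference of two such solutions is bounded on finite time intervals. The maximum principle therefore gives
\begin{equation}\label{contr}
|u_t-u_t'|\le e^t\sup|u_0-u_0'| .
\end{equation}
In particular, invariance is preserved. Let $u_0$ be invariant, and put $\tilde\phi_t=\phi_\omega+u_t$ and $A=\sup|u_0|$. Taking $u_0'=0$ gives $|\tilde\phi_t-\sigma_t^*\phi_\omega|\le Ae^t$. This implies the first condition of \eqref{hyp}. By convexity along orbits and \eqref{Fhat},
\[
f+Vu_t\ge\tilde\phi_t-\sigma_{-1}^*\tilde\phi_t\ge f\circ\sigma_{t-1}-2Ae^t\ge(e^{-1}\hat F-2A)e^t-n .
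\]
So the second condition holds when $r$ is large. Theorem \ref{local} and \eqref{contr} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{blowup}]
The shrinker $X$ of \cite{FIK} has bounded curvature. Its field $Z$ is a positive multiple of the Euler field, and we may take $\rho=|z|^2$. Linearizing the circle action identifies a neighborhood of the exceptional divisor in $M$ with a neighborhood of $\overline U\subset X$, for small $r$.

We may assume that $\eta$ is invariant. Then $\hat\omega_0-p^*\eta$ is the Ricci form of an invariant volume form, and $\eta$ has an invariant local potential. So $\hat\omega_0=dd^c\tilde\phi_0$ near $\overline U$ for an invariant weight $\tilde\phi_0$. Let $\tilde\phi_t=\phi_\omega+u_t$ be the corresponding solution of \eqref{wflow}.

By \cite[Section 2]{SW}, the function $\int_0^s\log(\hat\omega_\tau^n/\hat\omega_0^n)\,d\tau$ is bounded and $\hat\omega_s\ge c\,p^*\eta$, uniformly for $s<1$. Integrating \eqref{wflow}, the first fact gives $|u_t|\le Ce^t$. The second shows that $\tilde\phi_t-c'e^t\rho$ is positive for some $c'>0$. Its moment map is then at least $-n$, that is, $f+Vu_t\ge c'e^tV\rho-n$. Thus \eqref{hyp} holds. The last assertion follows from Theorem \ref{local} and the analogue of \eqref{contr} on $M$.
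\end{proof}

\section{Concluding remarks}

\begin{rem}
The proof does not use uniqueness of solitons, and so it gives a proof of it. Let $\omega'$ be a second shrinker on $X$ with bounded curvature and the same $V$. By \eqref{Fhat} for $\omega'$, the solution $\sigma_t^*\omega'$ satisfies \eqref{hyp}. Hence $\omega'=\gamma^*\omega$ for some $\gamma\in G$. Compare \cite{Cif,Esp}.
\end{rem}

Invariance is used in two essential places. It localizes $a$ to levels of the moment map, in Lemma \ref{hom}. It also removes the nonconstant holomorphic functions, which would destroy the convexity in Proposition \ref{geo}(3).

\begin{q}
Does Theorem \ref{main} hold for every $u_0\in\mathcal P$? By Theorem \ref{reg}, it would suffice to prove Theorem \ref{gauge} without symmetry, allowing a pluriharmonic correction to the potential.
\end{q}

\begin{q}
The slowest mode of the linearized flow which is not a change of gauge decays like $e^{-(\lambda-1)t}$. Does \eqref{conv} hold with $\kappa=\lambda-1$ on every noncompact shrinker with bounded curvature?
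\end{q}

\end{document}
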